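\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\capa}{\mathrm{Cap}}
\newcommand{\ball}{\mathcal B}
\newcommand{\cW}{\mathcal W}

\begin{document}
\centerline{\bf\large THE K\"AHLER-EINSTEIN POTENTIAL AND THE}
\centerline{\bf\large BERGMAN KERNEL ON A STABLE DEGENERATION}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Let $(M,\omega)$ be a compact K\"ahler manifold of dimension $n$ with $Ric(\omega)=\pm\omega$. Its Bergman function $\rho_k$ is the sum of the squared norms of an orthonormal basis of $H^0(M,K_M^{\mp k})$. A lower bound for $\rho_k$ that is uniform in $M$ is Tian's partial $C^0$ estimate \cite{T1}. It lets a projective embedding determine the K\"ahler-Einstein volume form up to a bounded factor. Such a bound depends on what happens at the singularities of limit spaces. With this in view Song \cite{S1} studied the Bergman kernel near an orbifold point; see also Dai-Liu-Ma \cite{DLM}. All non-collapsed limits are covered by the following theorem.

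\begin{theorem}\textnormal{(Donaldson-Sun \cite{DS})}
Given $n$ and $d$, there are $k$ and $\epsilon>0$ such that $\rho_k\geq\epsilon$ on every $(M,\omega)$ as above with $\diam M\leq d$.
\end{theorem}

The diameter bound is automatic for positive curvature. For negative curvature it fails. The limits are then stable varieties, with log canonical (lc) singularities, and the metrics collapse near the non-klt locus. The question becomes how far the K\"ahler-Einstein volume form is from an algebraic one. We answer it for every stable variety and every degeneration.

Let $(X,\Delta)$ be a projective lc pair of dimension $n$, where $\Delta$ is an effective $\mathbf Q$-divisor and $K_X+\Delta$ is ample. Embed $X$ by sections $s_i$ of $q(K_X+\Delta)$. Put $\theta=\frac1q\omega_{FS}$, and let $\mu$ be the measure $(\sum|s_i|^2)^{1/q}$. Berman-Guenancia \cite{BG} showed that
\begin{equation}\label{KE}
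(\theta+dd^c\varphi)^n=e^\varphi\mu,\qquad dd^c=\sqrt{-1}\partial\bar\partial,
\end{equation}
has a unique $\theta$-psh solution of full mass. The K\"ahler-Einstein metric is $\omega=\theta+dd^c\varphi$.

The potential $\varphi$ is locally bounded off the non-klt locus \cite{S2}. Its growth near that locus is known when there is a model metric, as for normal crossing divisors \cite{Kob,TY,GW} and locally symmetric cusps \cite{DFS,FHJ}. In general Di Nezza-Guedj-Guenancia \cite{DGG} proved a lower bound of the form $-(n+\nu+\epsilon)\log(-\log|s|)-C_\epsilon$. Here $s$ vanishes on the non-klt locus and $\nu$ is the largest number of lc divisors that meet on a resolution. Further estimates are due to Datar-Fu-Song \cite{DFS} and Tang \cite{Tang}. To our knowledge matching upper and lower bounds were not known, even for a general isolated lc singularity.

Take a log resolution $\pi:Y\to X$. An \emph{lc stratum} is an irreducible component of an intersection of divisors of log discrepancy zero on $Y$. Its image is an \emph{lc center}. For $j=1,\dots,n$ define
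\begin{align*}
N_j&=\text{the union of the lc centers of dimension}\leq n-j,\\
M_j&=\text{the union of the images of the lc strata of dimension}\leq n-j.
\end{align*}
Thus $N_1$ is the non-klt locus. Using the distance of the ambient projective space, put
\begin{equation}\label{st}
\sigma_j=e+\log^+\frac1{\dist(\cdot,N_j)},\qquad \tau_j=e+\log^+\frac1{\dist(\cdot,M_j)},
\end{equation}
with the value $e$ when the set is empty.

\begin{theorem}\label{A}
For every projective lc pair with $K_X+\Delta$ ample there is a constant $C$ such that on $X\setminus N_1$
\begin{equation}\label{main}
\Big|\,\varphi+\sum_{j=1}^n\log(\sigma_j\tau_j)\Big|\leq C.
\end{equation}
\end{theorem}

This covers all stable varieties, by normalization. The same formula holds uniformly in degenerating families. Let $f:X\to B$ be a stable family of $n$-folds with a semistable resolution, smooth outside a divisor $D\subset B$. The definition is in Section 2; every algebraic family of canonically polarized manifolds takes this form after an alteration of its base. Define $N_j,M_j,\sigma_j,\tau_j$ from the pair $(X,f^*D)$, reading ``dimension'' as relative dimension over the image in $B$. Let $\varphi$ solve (\ref{KE}) on each fiber $X_b$, $b\notin D$.

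\begin{theorem}\label{B}
The estimate (\ref{main}) holds on $X_b$, with $C$ independent of $b\in B\setminus D$.
\end{theorem}

Comparable information was available for normal crossing and toroidal degenerations, from the model metrics of Tian \cite{T2} and Ruan \cite{R}. For general degenerations, Song \cite{S2} and Song-Sturm-Wang \cite{SSW} described the part that does not collapse. Theorem \ref{B} lets us measure the rest, which extends the collar lemma for hyperbolic surfaces to all dimensions. We write $\asymp$ for equality up to a factor bounded above and below, independently of the point and the fiber.

\begin{theorem}\label{G}
On the K\"ahler-Einstein manifolds $(X_b,\omega)$, $b\in B\setminus D$, the following hold with uniform constants.
\begin{enumerate}
\item Unit balls satisfy $\Vol\,\ball(x,1)\asymp\prod_j\sigma_j(x)^{-1}$.
\item Each $\sigma_j$ and $\tau_j$ varies by a bounded factor on a unit ball. Conversely, a connected set on which each varies by at most a factor $2$ has bounded diameter. Moreover $1+\diam X_b\asymp\max_{X_b}\log\sigma_1$.
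\item Fix $k$ large and divisible, and put $\Theta=\max_{X_b}\prod_j\sigma_j^{k-1}\tau_j^k$. Then
$$C^{-1}\Theta^{-1}(\log\Theta)^{-2n}\leq\min_{X_b}\rho_k\leq C\Theta^{-1}(\log\Theta)^{2nk}.$$
\end{enumerate}
\end{theorem}

In particular we find what replaces Theorem 1.1 when there is no diameter bound.

\begin{corollary}\label{U}
Given $n$ and $V$, there are $k$ and $C$ with the following property. Let $(M,\omega)$ be a compact K\"ahler $n$-fold with $Ric(\omega)=-\omega$ and volume at most $V$. Then both $\min_M\rho_k$ and $\min_x\Vol\,\ball(x,1)$ lie between
$$C^{-1}e^{-C\,\diam M}\qquad\text{and}\qquad Ce^{-\diam M/C}.$$
\end{corollary}

We use no model metric. The lower bound for $\varphi$ comes from Ko\l odziej's capacity method \cite{K1}, applied on regions where the $\sigma_j$ and $\tau_j$ are roughly constant. The idea of proving a Skoda inequality uniformly for a collapsing measure is due to Y. Li \cite{Li}, for Calabi-Yau degenerations. There a single scale occurs, whereas here there are up to $2n$ unrelated ones. For the upper bound we must pass from a large value of $\varphi$ at one point to large values on a set of large measure. We do so by descending a chain of lc strata, using Koll\'ar's linking theorem and a finite-scale form of Izumi's inequality.

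\section{Log canonical pairs and stable families}

\begin{definition}
A \emph{stable family with a semistable resolution} consists of a flat morphism $f:X\to B$ from a normal projective variety onto a smooth one, a simple normal crossing (snc) divisor $D\subset B$, and a projective log resolution $\pi:Y\to X$ of $(X,\Delta)$, where $\Delta=f^*D$, such that:
\begin{enumerate}
\item the fibers are reduced and connected of dimension $n$, and smooth over $B\setminus D$;
\item $(X,\Delta)$ is lc and $K_{X/B}$ is $f$-ample;
\item near each point of $Y$ and its image there are coordinates $(z,t')$ and $(t,t')$ in which $D=\{t_1\cdots t_m=0\}$, the exceptional locus lies in $\{z_1\cdots z_{n+m}=0\}$, and $f\pi$ is given by $t_a=\prod_{i\in J_a}z_i^{b_i}$, with $b_i\geq1$ and with disjoint \emph{blocks} $J_a$.
\end{enumerate}
\end{definition}

Take any projective family of canonically polarized manifolds over an irreducible variety. After an alteration of the base, it agrees over a dense open set with a family of this kind. This follows from the properness of the moduli of stable varieties and \cite[Theorem 4.54]{Ko2}, together with semistable reduction \cite{ALT}. We use this fact only for Corollary \ref{U}.

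For such a family, embed $X$ by sections $s_i$ of $qK_{X/B}+f^*\mathcal H$, where $\mathcal H$ is an ample line bundle with a positively curved metric. Put $\theta=\frac1q\omega_{FS}$, and $\mu_b=(\sum|s_i|^2)^{1/q}$ on $X_b$. Let $\mu=\mu_b\otimes\mu_B$, where $\mu_B$ is a volume form locally comparable to $|dt'|^2\prod|dt_a/t_a|^2$.

The fiberwise solution $\varphi$ is $\theta$-psh on the total space over $B\setminus D$, by Schumacher \cite{Sch}. Near a point where $f$ is smooth the fibers contain coordinate balls of fixed size, so the Schwarz lemma for volume forms bounds $\varphi$ above. The remaining points have codimension at least two in the normal variety $X$. Hence $\varphi$ extends to a $\theta$-psh function on $X$, and is bounded above.

From now on we treat Theorems \ref{A} and \ref{B} together. For Theorem \ref{A} we let $B$ be a point, so that $\mu_b=\mu$ and there are no blocks. The letters $C,c,\gamma$ denote positive constants, independent of the point and of $b\notin D$. We cover $Y$ by finitely many polydiscs $\{|z_i|<1/4\}$, with coordinates as above defined beyond $\{|z_i|\leq1\}$. In each chart
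\begin{equation}\label{mu}
\pi^*\mu\asymp|dt'|^2\prod_i|z_i|^{2A_i}|dz_i/z_i|^2,
\end{equation}
where $A_i\geq0$ is the log discrepancy of $\{z_i=0\}$. Let $\omega_Y$ be the Fubini-Study form of a projective embedding of $Y$.

\begin{lemma}\label{equi}
Let $S$ be $Y$ or an lc stratum, and let $\pi(S)$ have relative dimension $d$. Then all fibers of $\pi(S)\to B$ have dimension at most $d$. If $b\in f\pi(S)$ lies only on those components of $D$ that contain $f\pi(S)$, then every component of the fiber $S_b$ has image of dimension $d$ in $X$.
\end{lemma}

\begin{proof}
By the local form, $S\to f\pi(S)$ is flat, and smooth over the points $b$ in question. An irreducible $V\subset Y$ has image of dimension at least $i$ exactly when $\int_V\pi^*\theta^i\wedge\omega_Y^{\dim V-i}>0$. These integrals are the same for all fibers. Since $S$ is irreducible, they are also the same for all components of the fibers over those points.
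\end{proof}

We need Koll\'ar's linking theorem \cite[Theorem 4.40]{Ko1} in the following form. Let $g:(Y',\Delta')\to X'$ be a projective morphism from a dlt pair with $K_{Y'}+\Delta'\sim_{\mathbf Q,g}0$, and let $g^{-1}(p)$ be connected. Let $Z$ be minimal among the lc centers meeting $g^{-1}(p)$. Then every lc center meeting $g^{-1}(p)$ contains one that is $\mathbf P^1$-linked to $Z$. Linked centers have the same dimension and the same image.

\begin{lemma}\label{link}
Let $S$ be $Y$ or an lc stratum, let $S^*$ be an lc stratum, and let $p\in\pi(S^*)$. Every connected component $\Gamma$ of $S\cap\pi^{-1}(p)$ meets an lc stratum $S'\subset S$ such that $\pi(S')\subset\pi(S^*)$ and the relative dimension of $S'$ is at most that of $S^*$.
\end{lemma}

\begin{proof}
Pass to an \'etale neighborhood of $p$ that splits the Stein factorizations of all strata. Then each stratum has a connected fiber over $p$. Replace $S$ by its component through $\Gamma$, and $S^*$ by a component meeting $\pi^{-1}(p)$. Let $S'$ be minimal among the lc strata in $S$ that meet $\pi^{-1}(p)$. It meets $\Gamma$.

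Let $\Delta_Y$ be the strict transform of $\Delta$ plus the reduced exceptional divisor. Then $K_Y+\Delta_Y=\pi^*(K_X+\Delta)+E$, where $E\geq0$ is exceptional and its components have positive log discrepancy. A minimal model program over $X$ contracts $E$ and ends with a crepant dlt model \cite[Theorem 1.8]{Bi}. Each step is $E$-negative, so the program is an isomorphism on $Y\setminus E$. This set contains the generic points of all lc strata. Hence the lc strata correspond bijectively to the lc centers of the dlt model, preserving inclusions, dimensions and images. By the linking theorem $S^*$ contains an lc stratum with the same dimension and image as $S'$. All fibers of $S^*\to f\pi(S^*)$ have the same dimension, and the lemma follows.
\end{proof}

Next we choose projections adapted to the $N_j$. Fix $p\in X$. By Lemma \ref{equi}, $N_j$ meets the fiber through $p$ in dimension at most $n-j$. So we can successively choose forms $P_1,\dots,P_n,P_0$ of one large degree, with no common zero on that fiber, such that $P_j|_{N_j}=0$ for $j\geq1$ and $P_0(p)\neq0$. They define finite maps $F:X_b\to\mathbf{CP}^n$ of fixed degree for $b$ in a compact neighborhood of $f(p)$. Put
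$$w_j=P_j/P_0,\qquad F_j=(w_j,\dots,w_n).$$
Let $U$ be the set of points over this neighborhood where all $|w_j|<1/e$. After scaling $P_0$ it is a neighborhood of $p$. Fix finitely many such $U$ covering $X$. Since $|w_j|\leq C\,\dist(\cdot,N_j)$, we have
\begin{equation}\label{wj}
-\log|w_j|\geq\max(1,c\sigma_j)\qquad\text{on }U.
\end{equation}

Finally we replace the functions (\ref{st}) by smooth ones. For a subvariety $N$, let $|I_N|^2\leq1$ be the sum of the squared norms of forms of one degree generating its ideal, with $|I_\emptyset|=1$. Put $\psi_N=K_0-\log|I_N|^2$. Then $dd^c\psi_N\leq C_0\theta$ with $C_0$ independent of $K_0$. By the \L ojasiewicz inequality $\psi_{N_j}$ and $\psi_{M_j}$ are comparable to the functions (\ref{st}), and from now on $\sigma_j=\psi_{N_j}$ and $\tau_j=\psi_{M_j}$. Write
$$\ell=(\ell_1,\dots,\ell_{2n})=(\log\sigma_1,\dots,\log\sigma_n,\log\tau_1,\dots,\log\tau_n),\qquad\Phi=-\sum\ell_i.$$
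We fix $K_0\geq e$ so large that
\begin{equation}\label{ell}
-dd^c\ell_i\geq-\frac{\theta}{8n}+\sqrt{-1}\partial\ell_i\wedge\bar\partial\ell_i.
\end{equation}
Our aim is to bound $\varphi-\Phi$.

\section{The local model}

We write $|K|$ for Lebesgue measure. In the second part of the next lemma it matters that the threshold involves only $\bar\sigma_j$, and not the larger scales $\bar\sigma_1,\dots,\bar\sigma_{j-1}$.

\begin{lemma}\label{meas}
Let $\bar\sigma_j,\bar\tau_j\geq1$ and $\bar\tau=\prod\bar\tau_j$. Let $\mathcal R\subset X_b$ be the set where $\sigma_j\leq\bar\sigma_j$ and $\tau_j\leq\bar\tau_j$ for all $j$.
\begin{enumerate}
\item $\mu_b(\mathcal R)\leq C\bar\tau$.
\item There is $C_1$ such that, for every Borel set $K\subset\mathbf C^{n-j+1}$ with $|K|\leq e^{-C_1\bar\sigma_j}$,
$$\mu_b(\mathcal R\cap U\cap F_j^{-1}K)\leq C\bar\tau|K|^\gamma.$$
\end{enumerate}
\end{lemma}

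\begin{proof}
We work in one chart, on the part where the $|z_i|$ have a given order. In each block, call the index with the smallest $|z_i|$ \emph{leading}. Let $\Lambda$ be the set of the $n$ indices that are not leading. The $z_i$, $i\in\Lambda$, are coordinates on the fiber, with boundedly many sheets. Call $i$ \emph{slow} if $A_i=0$ and, in case $i$ lies in a block, the leading index of that block also has log discrepancy zero. By (\ref{mu}),
\begin{equation}\label{mub}
\mu_b\leq C\prod_{i\text{ not slow}}|z_i|^{2c}\prod_{i\in\Lambda}|dz_i/z_i|^2.
\end{equation}
We refer to products of the factors $|dz_i/z_i|^2$ as Haar measure.

Let $z_{i_1},z_{i_2},\dots$ be the slow coordinates in $\Lambda$, in order of increasing modulus. The first $l$ of them, together with the leading coordinates of their blocks, define an lc stratum of relative dimension $n-l$. The point is within $C|z_{i_l}|$ of this stratum, whose image lies in $M_l$. So $-\log|z_{i_l}|\leq C\bar\tau_l$ on $\mathcal R$. Hence the projection of $\mathcal R$ to any set of slow coordinates in $\Lambda$ has Haar measure at most $C\bar\tau$. With (\ref{mub}) this proves part 1.

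For part 2, take the charts so small that the $w_l$ are holomorphic near their closures. We may assume $\kappa=|K|>0$. Put $\delta_k=\kappa^{\beta^k}$ for $1\leq k\leq k_0=2(n+m)+3$, where $\beta<1/4$ is chosen below. These numbers increase with $k$. By (\ref{mub}), the part of $\mathcal R$ where a coordinate that is not slow has modulus below $\delta_{k_0}$ has measure at most $C\bar\tau\delta_{k_0}^c$. We discard it. At each remaining point some interval $[\delta_k,\delta_{k+2})$ contains no $|z_i|$. So we may fix $k$ and a set $I$, put $\eta=\delta_{k+2}$ and $\delta=\eta^{1/\beta}$, and assume
$$|z_i|<\delta^{1/\beta}\quad(i\in I),\qquad|z_i|\geq\eta\quad(i\notin I).$$
The set $I$ consists of slow indices and contains the leading index of each block it meets. Let $S$ be the lc stratum $\{z_I=0\}$, or $Y$ if $I$ is empty. If $\pi(S)\subset N_j$, then $\sigma_j\geq c\beta^{k_0}C_1\bar\sigma_j$ on our set. For $C_1$ large this contradicts $\sigma_j\leq\bar\sigma_j$. So $\pi(S)$ has relative dimension $n-i_0$ with $i_0<j$.

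For $i\in\Lambda\setminus I$ let $\xi_i=z_i\partial_i-(b_i/b_{i'})z_{i'}\partial_{i'}$, where $i'$ leads the block of $i$. The second term is omitted if $i$ is in no block. On the fibers of $Y\to B$ this field is $\partial/\partial\log z_i$. At points of $S$ where no other $z_i$ vanishes, the $\xi_i$ span the tangent space of the fiber of $S\to B$. Let $G$ be the sum of the squared moduli of the minors of order $n-j+1$ of the matrix $(\xi_iw_l)_{l\geq j}$. By Lemma \ref{equi}, each component of such a fiber of $S$ maps onto a variety of dimension $n-i_0$ inside $\{P_1=\dots=P_{i_0}=0\}$. On it $(w_{i_0+1},\dots,w_n)$ is generically finite. Thus $G$ vanishes on no open subset of that fiber.

For a fiber of $S$, let $\Xi$ be the set of values of $z_{\Lambda\setminus I}$ at which, on some sheet, $G<\delta$ and $\eta\leq|z_i|\leq1$ for all $i\notin I$. Regard $\eta$ and $\delta$ for a moment as independent. By compactness there is $\delta(\eta)>0$ such that for $\delta<\delta(\eta)$ no $\Xi$ contains a ball of radius $\eta^{2n+1}$. The sets $\Xi$ form a bounded subanalytic family, so we may take $\delta(\eta)\geq c\eta^C$. Choose $\beta$ with $1/\beta\geq C+1$. Then our $\delta$ is below $\delta(\eta)$ once $C_1$ is large. Each $\Xi$ lies within $\eta^{2n+1}$ of its boundary, so $|\Xi|\leq C\eta^{2n+1}$ by the uniform covering bound for such families \cite{YC}. Its Haar measure is therefore at most $C\eta$.

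Now slice the fiber over $b$ by fixing $z_{I\cap\Lambda}$. Setting $z_I=0$ maps the slice into one fiber of $S$, and changes $G$ by at most $C\delta^{1/\beta}$. So $G\geq\delta/2$ on the slice, outside $\Xi$. There some minor has squared modulus at least $c\delta$. Fix the variables that do not occur in that minor. Then $F_j=w$ has boundedly many nondegenerate solutions, by uniform finiteness in subanalytic families. By the area formula, $F_j^{-1}K$ meets the slice in Haar measure at most
$$C\eta+C\kappa\delta^{-1}|\log\eta|^n\leq C\kappa^\gamma.$$
Integrating over the slow variables $z_{I\cap\Lambda}$ gives the factor $C\bar\tau$.
\end{proof}

\section{The Monge-Amp\`ere equation}

\begin{lemma}\label{one}
Let $u\leq0$ be subharmonic on the unit disc, let $s\geq1$, and let $m=\max_{|w|\leq e^{-s}}u>-\infty$. Then $|\{|w|\leq e^{-s}:u<Lm\}|\leq Ce^{-cLs}$ for $L\geq C$, with absolute constants.
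\end{lemma}

\begin{proof}
Write $u=u'+u''$, where $u'$ is the Green potential of the Riesz measure of $u$ restricted to $\{|w|<e^{-s/2}\}$. Let $\nu$ be the mass of this measure. The function $u''\leq0$ is harmonic on that disc, so Harnack's inequality gives $u''\geq Cm$ on $\{|w|\leq e^{-s}\}$. On this smaller disc $u'\leq-cs\nu$, whence $\nu\leq C|m|/s$. If $\nu>0$, Jensen's inequality gives $\int e^{-u'/\nu}\leq C$. Chebyshev's inequality finishes the proof.
\end{proof}

A \emph{box} is a nonempty set $Q(a,R)=\{x\in X_b:|\ell(x)-a|_\infty<R\}$. For a box put $\bar\sigma_j=e^{a_j+R}$, $\bar\tau_j=e^{a_{n+j}+R}$, $\bar\sigma=\prod\bar\sigma_j$ and $\bar\tau=\prod\bar\tau_j$. Then $e^\Phi\asymp(\bar\sigma\bar\tau)^{-1}$ on the box. Here and below constants may depend on $R$, but not on $a$.

\begin{proposition}\label{sub}
Let $\Sigma\subset Q(a,R)$ be a Borel set with $\alpha=\mu_b(\Sigma)/\bar\tau>0$. There is a $\frac12\theta$-psh function $g$ on $X_b$ with $-1\leq g\leq0$ and
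$$(\tfrac12\theta+dd^cg)^n\geq c\,\alpha^{-1/2}e^\Phi\mu_b\qquad\text{on }\Sigma.$$
\end{proposition}

\begin{proof}
It is enough to obtain the inequality on $\Sigma\cap U$ for each $U$, and then to average. Put $\nu=\bar\tau^{-1}F_*(\mu_b|_{Q(a,R)\cap U})$. By (\ref{wj}), $\nu$ is carried by a polydisc $\Pi=\{|w_j|\leq e^{-s_j}\}$ with $1\leq s_j\asymp\bar\sigma_j$. By Lemma \ref{meas} it has bounded mass, and a density in $L^p$ for some $p>1$. Let $\capa$ be the Bedford-Taylor capacity in the ball $\mathbf B\subset\mathbf C^n$ of radius $4n$. Comparing $\mathbf B$ with polydiscs gives $\capa(\Pi)\asymp\bar\sigma^{-1}$.

We claim that every psh function $u\leq0$ on $\mathbf B$ satisfies
\begin{equation}\label{skoda}
\nu\{u<L^n\textstyle\max_\Pi u\}\leq Ce^{-cL},\qquad L>0.
\end{equation}
We may assume $L$ is large. Put $u_0=u$ and $u_j(w_{j+1},\dots,w_n)=\max_{|w_j|\leq e^{-s_j}}u_{j-1}$. These functions are psh and $u_n=\max_\Pi u$. Let $K_j$ be the set of $(w_j,\dots,w_n)$ in the projection of $\Pi$ where $u_{j-1}<Lu_j$. By Lemma \ref{one} and Fubini's theorem, $|K_j|\leq Ce^{-cLs_j}$. Since $s_j\asymp\bar\sigma_j$, Lemma \ref{meas} applies, and the preimage of $K_j$ has $\nu$-measure at most $Ce^{-cL}$. Outside these $n$ preimages $u\geq L^nu_n$. This proves (\ref{skoda}).

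Let $K\subset\Pi$ be compact with $\nu(K)>0$. Let $u_K^*$ be its relative extremal function, and $\delta=-\max_\Pi u_K^*$. Then $u_K^*\leq\delta u_\Pi^*$, so $\capa(K)\geq\delta^n\capa(\Pi)$. As $u_K^*=-1$ almost everywhere on $K$, (\ref{skoda}) with $L^n=1/(2\delta)$ gives $\nu(K)\leq C\delta^{4n}$. The measure $\nu'=\alpha^{-1/2}\bar\tau^{-1}F_*(\mu_b|_{\Sigma\cap U})$ satisfies $\nu'(K)\leq\alpha^{-1/2}\min(\alpha,\nu(K))\leq\nu(K)^{1/2}$. So for all Borel sets
$$\nu'(K)\leq C\min\big(1,(\capa(K)/\capa(\Pi))^2\big).$$

By \cite{K1} there is a continuous psh function $v$ on $\overline{\mathbf B}$, zero on the boundary, with $(dd^cv)^n=\capa(\Pi)\nu'$. Put $\kappa(s)=(\capa\{v<-s\}/\capa(\Pi))^{1/n}$. The comparison principle gives $r^n\capa\{v<-s-r\}\leq\int_{\{v<-s\}}(dd^cv)^n$, so
$$r\kappa(s+r)\leq C\min(1,\kappa(s)^2).$$
Thus $\kappa(s_0)\leq1$ for a uniform $s_0$, and increasing $s$ by $2C\kappa(s)$ halves $\kappa$. The increments have bounded sum, so $v\geq-C_2$ with $C_2$ uniform.

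Put $\tilde v=\max(v,2C_2\log(|w|/2n))$. It equals $v$ on the unit polydisc, and extends to $\mathbf C^n$ by the second entry. The function $\tilde v\circ F+2C_2\log|P_0|_{FS}$ is uniformly bounded and $C\theta$-psh on $X_b$. Its Monge-Amp\`ere measure is at least
$$\capa(\Pi)F^*\nu'\geq c\,\alpha^{-1/2}(\bar\sigma\bar\tau)^{-1}\mu_b\qquad\text{on }\Sigma\cap U.$$
Subtracting a constant and multiplying by a small constant gives $g$.
\end{proof}

\begin{lemma}\label{mass}
Let $v$ be $\theta$-psh on $X_b$ with $|v|\leq1$, and let $\bar\sigma_j>0$. The mass of $(\theta+dd^cv)^n$ on the set where all $\sigma_j\geq\bar\sigma_j$ is at most $C\prod\bar\sigma_j^{-1}$.
\end{lemma}

\begin{proof}
The part of this set in $U$ maps into a polydisc $\Pi$ as above, with $s_j=\max(1,c\bar\sigma_j)$. Over the unit polydisc, $\theta=dd^c\rho$, where $\rho$ is a multiple of $-\log|P_0|_{FS}$ and is bounded. The sum of $v+\rho$ over the sheets of $F$ is a bounded psh function on the unit polydisc. Its Monge-Amp\`ere measure dominates $F_*(\theta+dd^cv)^n$, as one sees off the branch locus. The capacity of $\Pi$ in the unit polydisc is $C\prod s_j^{-1}$.
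\end{proof}

\section{From a point to an lc stratum}

Let $S$ be $Y$ or an lc stratum, and fix $A\geq1$. Let $T$ be large and $\epsilon=e^{-T}$. Let $u\not\equiv-\infty$ be an $A(\pi^*\theta+T^{-1}\omega_Y)$-psh function on $S$. Write $M_u(y,r)$ for its supremum on the points of $S$ within distance $r$ of $y$, and put
$$a(y)=1-M_u(y,\epsilon).$$
Call $y$ \emph{good} if $u\leq0$ within distance $\sqrt\epsilon$ of $y$. In the next two lemmas, the constants and the lower bound on $T$ depend only on $A$ and on $\pi:Y\to X$.

Near a good point $y$, adding a local potential makes $u$ psh and changes it by $O(\sqrt\epsilon)$. The supremum of a psh function on a coordinate ball is convex in the logarithm of the radius. Hence
\begin{equation}\label{three}
M_u(y,r)\geq-Ca(y)|\log r|/T\qquad(0<r\leq\epsilon).
\end{equation}
Taking $r=\epsilon/2$ gives
\begin{equation}\label{doubling}
a(y')\leq Ca(y)\qquad\text{if $y$ is good and }\dist(y,y')\leq\epsilon/2.
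\end{equation}

The following is the Kiselman-Demailly regularization \cite{Ki,De}, patched as in \cite{BK}.

\begin{lemma}\label{reg}
There is $C_3\geq1$ with the following property. For each $\lambda\geq1/T$ there is an $(A\pi^*\theta+C\lambda\omega_Y)$-psh function $u^\lambda$ on $S$ such that $u^\lambda\leq M_u(\cdot,\epsilon)$ everywhere, and $u^\lambda(y)\geq-C\lambda T$ at each good point with $C_3a(y)\leq\lambda T$.
\end{lemma}

\begin{proof}
Put $k(y)=\inf_{0<r\leq\epsilon}[M_u(y,r)+\lambda\log(\epsilon/r)]$. By (\ref{three}), $k$ satisfies both inequalities. Cover $S$ by finitely many charts, with local potentials $\rho_\alpha$ for $A(\pi^*\theta+T^{-1}\omega_Y)$. In each chart put
$$k_\alpha(y)=\inf_{0<r\leq\epsilon}\Big[\sup_{|\xi|\leq r}(u+\rho_\alpha)(y+\xi)+\lambda\log(\epsilon/r)\Big]-\rho_\alpha(y).$$
By Kiselman's minimum principle $k_\alpha+\rho_\alpha$ is psh. A ball of radius $r$ in either sense contains a ball of radius $r/C$ in the other, and $\epsilon\leq\lambda$. So $k-C\lambda\leq k_\alpha\leq k+C\lambda$. Choose fixed smooth functions $\chi_\alpha\leq0$ that equal $-1$ near the boundary of the chart, and whose zero sets cover $S$. For large constants $C'$ and $C''$, the function $u^\lambda=\max_\alpha(k_\alpha+C'\lambda\chi_\alpha)-C''\lambda$ has the required properties.
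\end{proof}

Izumi's inequality compares the orders of vanishing of a function at different points over one point of a normal variety \cite{Iz,BFJ}. We need it at the finite scale $\epsilon$, and uniformly in the point below.

\begin{lemma}\label{izumi}
Let $\Gamma$ be a connected component of a fiber of $\pi|_S$, all of whose points are good. Then $a(y)\leq Ca(y')$ for all $y,y'\in\Gamma$.
\end{lemma}

\begin{proof}
The irreducible components of $\Gamma$ are bounded in number and in degree. Let $\Gamma'$ be one, of dimension $m\geq1$ and degree $d$. By compactness of the Chow variety there is a linear projection $p:\Gamma'\to\mathbf{CP}^m$ whose center has distance at least $c$ from $\Gamma'$. Then $\omega_Y=p^*\omega_{FS}+dd^c\rho$ on $\Gamma'$, with $-C\leq\rho\leq0$. The map $p$ is a covering of degree $d$ over a Zariski open set $O$. For $w\in O$ let $a_1(w)\leq\dots\leq a_d(w)$ be the values of $a$ on $p^{-1}(w)$. We claim that
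\begin{equation}\label{ai}
a_i(w)\leq Ca_i(w')\qquad(w,w'\in O).
\end{equation}

Take $\lambda=C_3a_i(w')/T$. Let $v$ be the function on $O$ given by the largest sum of $u^\lambda+C\lambda\rho$ over $i$ distinct sheets. Since $\pi^*\theta$ vanishes on $\Gamma$, $v$ is $C\lambda\omega_{FS}$-psh. It is nonpositive, so it extends to $\mathbf{CP}^m$. By Lemma \ref{reg}, $v(w')\geq-C\lambda T$.

Put $\delta=(c\epsilon)^d$. By the Bernstein-Walsh inequality, the supremum of $v$ on a ball of radius $\delta$ is at least $\sup v-C\lambda|\log\delta|$. So there is $w''\in O$ within $\delta$ of $w$ with $v(w'')\geq-C\lambda T$. All summands of $v$ are nonpositive. Hence $u^\lambda\geq-C\lambda T$, and so $a\leq C\lambda T$, at $i$ points over $w''$.

Join $w''$ to $w$ by a path in $O$ inside the ball of radius $\delta$ about $w$. Affine coordinates on $\Gamma'$ are roots of monic polynomials of degree $d$, whose coefficients are uniformly Lipschitz near $w$. So each lift of the path has diameter at most $C\delta^{1/d}\leq\epsilon/2$. By (\ref{doubling}), $a\leq C\lambda T$ at $i$ distinct points over $w$. This is (\ref{ai}).

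By (\ref{ai}) and (\ref{doubling}), the values of $\log a$ on $\Gamma$ lie in boundedly many intervals of bounded length. By (\ref{doubling}), $\log a$ has bounded oscillation near each point. Since $\Gamma$ is connected, it has bounded oscillation on $\Gamma$.
\end{proof}

For $x\in X\setminus N_1$ consider the open set
$$\cW_R(x)=\{x'\in X:\ell_i(x')>\ell_i(x)-R\text{ for all }i\}.$$

\begin{proposition}\label{spread}
There are constants $R>1$ and $C_4$ with the following property. Let $u$ be $\theta$-psh on $X$, with $u\leq0$ on $\cW_R(x)$ and $u(x)\geq-1$. Then there are $b\notin D$ and a Borel set $\Sigma\subset X_b\cap\cW_{R-1}(x)$ such that
$$u>-C_4\ \text{ on }\Sigma,\qquad\mu_b(\Sigma)\geq c\prod_j\tau_j(x).$$
\end{proposition}

\begin{proof}
\emph{The scales.} List the sets $N_j,M_j$ as $G_1,\dots,G_{2n}$ so that the numbers $L_i=\psi_{G_i}(x)$ decrease. Let $r$ be the number of indices with $L_i\geq C_*$, where $C_*$ is a large constant. Then $\dist(x,G_i)\leq e^{-c_0L_i}$ for $i\leq r$, with $0<c_0<1$. By the \L ojasiewicz inequality there is $\gamma<1$ such that, for $S$ equal to $Y$ or an lc stratum and $y\in S$,
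\begin{equation}\label{loj}
\dist(y,S\cap\pi^{-1}G_i)\leq\dist(\pi y,G_i)^\gamma
\end{equation}
whenever the right side is small. Put $T_i=(\gamma/2)^ic_0L_i$ and $\epsilon_i=e^{-T_i}$, so that $\epsilon_1\leq\dots\leq\epsilon_r$. The constants $C$ below do not depend on $C_*$ or $R$. Having fixed $C_*$, we take $R$ so large that
\begin{equation}\label{inW}
\dist(x',G_l)\leq C\sqrt{\epsilon_l}\ \text{ for all }l\leq r\quad\Longrightarrow\quad x'\in\cW_{R-1}(x).
\end{equation}

\emph{The descent.} Put $S_0=Y$ and $u_0=u\circ\pi$, and choose $y_0$ over $x$. For $1\leq i\leq r$ we construct an lc stratum $S_i\subset S_{i-1}$, a point $y_i\in S_i$ and a function $u_i$ on $S_i$ such that:
\begin{enumerate}
\item[(a)] $\pi(S_i)\subset G_i$, and $S_i$ has relative dimension at most $n-j$ if $G_i$ is the entry $M_j$ of the list;
\item[(b)] $\dist(\pi y_i,x)\leq C\epsilon_i$;
\item[(c)] $u_i$ is $C(\pi^*\theta+T_i^{-1}\omega_Y)$-psh, $u_i\leq M_{u_{i-1}}(\cdot,\epsilon_i)$, and $u_i(y_i)\geq-C$.
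\end{enumerate}
Suppose this is done up to $i-1$. By (b) and (\ref{loj}) there is $y'\in S_{i-1}\cap\pi^{-1}G_i$ within $\epsilon_i/2$ of $y_{i-1}$. Thus $M_{u_{i-1}}(y',\epsilon_i)\geq-C$. Let $\Gamma$ be the connected component through $y'$ of the fiber of $\pi|_{S_{i-1}}$. By Lemma \ref{link} there are $S_i$ as in (a) and a point $y_i\in\Gamma\cap S_i$. Since $\pi y_i=\pi y'$, (b) holds.

We check that all points of $\Gamma$ are good for $u_{i-1}$ at the scale $\epsilon_i$. Let $y\in S_{i-1}$ be within $\sqrt{\epsilon_i}$ of $\Gamma$. Iterating (c), $u_{i-1}(y)$ is at most the supremum of $u_0$ over points that are within $C\epsilon_i$ of $y$ and within $C\epsilon_l$ of $S_l$ for each $l<i$. The image of such a point is within $C\epsilon_l$ of $G_l$ for $l<i$. It is also within $C\sqrt{\epsilon_i}$ of $x$, and so within $C\sqrt{\epsilon_l}$ of $G_l$ for $i\leq l\leq r$. By (\ref{inW}), $u_{i-1}(y)\leq0$.

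Lemma \ref{izumi}, with $T=T_i$, now gives $M_{u_{i-1}}(y_i,\epsilon_i)\geq-C$. Apply Lemma \ref{reg} with $\lambda=C/T_i$, and put $u_i=u_{i-1}^\lambda|_{S_i}$. This gives (c).

\emph{The last chart.} Iterating (c) from $y_r$, we find $y^*\in Y$ with $u_0(y^*)\geq-C$, within $C\epsilon_r$ of $y_r$ and within $C\epsilon_l$ of each $S_l$. If $r=0$ we take $y^*=y_0$. Choose a chart with $|z_i(y_r)|<1/4$. There $S_l=\{z_i=0:i\in I_l\}$, with $I_1\subset\dots\subset I_r$. For $i\in I_r$ let $l(i)$ be the least $l$ with $i\in I_l$. Let $\mathcal A$ be the set where $t'$ lies in a ball of fixed radius about $t'(y^*)$, and
$$\epsilon_{l(i)}\leq|z_i|\leq\epsilon_{l(i)}^{3/4}\quad(i\in I_r),\qquad\tfrac14\leq|z_i|\leq\tfrac12\quad(i\notin I_r).$$
By (\ref{mu}), $\mu$ is comparable on $\mathcal A$ to Haar measure times $|dt'|^2$. So $\mu(\mathcal A)\asymp\prod_{i\in I_r}L_{l(i)}$.

By (\ref{inW}), the polydisc with radii $\epsilon_{l(i)}^{1/2}$ for $i\in I_r$, and $1$ otherwise, maps into $\cW_{R-1}(x)$. On it $u_0$ differs by a bounded amount from a nonpositive psh function. Consider a nonpositive subharmonic function of one variable $z_i$ on the corresponding disc. By the Poisson inequality, its mean on the circle of radius $\epsilon_{l(i)}^{5/8}$ (or $3/4$ if $i\notin I_r$) is at least $C$ times its value at $z_i(y^*)$. By convexity of circular means, the same holds for the circles occurring in $\mathcal A$. Applying this in each variable in turn, and the mean value inequality in $t'$, we find that the mean of $u_0$ over $\mathcal A$ is at least $-C$. So for $C_4$ large, $\mathcal A'=\mathcal A\cap\{u_0>-C_4\}$ has at least half of the measure of $\mathcal A$.

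In each block that meets $I_r$, mark one index $i$ with $l(i)$ least. The image of $\mathcal A$ in $B$ has $\mu_B$-measure at most $C\prod_{i\text{ marked}}L_{l(i)}$. By Fubini's theorem there is $b\notin D$ such that $\Sigma=X_b\cap\pi(\mathcal A')$ satisfies
$$\mu_b(\Sigma)\geq c\prod_{i\in I_r\text{ unmarked}}L_{l(i)}.$$
The number of unmarked indices in $I_l$ is $n$ minus the relative dimension of $S_l$. So by (a), whenever $\tau_j(x)\geq C_*$, at least $j$ factors of this product are at least $\tau_j(x)$. The product is therefore at least $c\prod\tau_j(x)$.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
\emph{The lower bound.} Fix a smooth function $\chi\geq0$ on $\mathbf R$ with $|\chi'|,|\chi''|\leq1/4$, such that $\chi=0$ on $[-1,1]$ and $\chi\geq2$ outside $[-19,19]$. For $a\in\mathbf Z^{2n}$ put $\Phi_a=\Phi-\sum_i\chi(\ell_i-a_i)$. By (\ref{ell}) it is $\frac12\theta$-psh. Let $g_a$ be given by Proposition \ref{sub} for $\Sigma=Q(a,20)$, where $\alpha\leq C$ by Lemma \ref{meas}. Put $g_a=0$ if this set is empty. On $X_b\setminus N_1$ define
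$$v=\sup_a(\Phi_a+g_a).$$
Then $\Phi-1\leq v\leq\Phi$. Near a point $x$, the supremum is a maximum over the finitely many $a$ with $x\in Q(a,20)$, since the other terms are at most $\Phi-2$. Each of these terms has Monge-Amp\`ere measure at least $ce^\Phi\mu_b$ near $x$, and hence so does their maximum. As $v$ is bounded above, it extends to a $\theta$-psh function on $X_b$. So $\underline v=v+\log c$ satisfies $(\theta+dd^c\underline v)^n\geq e^{\underline v}\mu_b$.

Since $\varphi$ has full mass, the comparison principle \cite[Corollary 2.3]{BEGZ}, applied on a resolution, gives
$$\int_{\{\varphi<\underline v\}}e^{\underline v}\mu_b\leq\int_{\{\varphi<\underline v\}}(\theta+dd^c\underline v)^n\leq\int_{\{\varphi<\underline v\}}e^\varphi\mu_b.$$
Thus $\varphi\geq\underline v$ almost everywhere, and so everywhere. Hence $\varphi\geq\Phi-C$.

\emph{The upper bound.} Let $x\in X\setminus N_1$ lie over $B\setminus D$. With $R$ as in Proposition \ref{spread}, put
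$$H=1+\sup_{\cW_R(x)}\varphi-\varphi(x),\qquad u=H^{-1}\Big(\varphi-\sup_{\cW_R(x)}\varphi\Big).$$
The proposition gives $b$ and $\Sigma$. On $\Sigma$ we have $\varphi\geq\varphi(x)-C_4H$, so
\begin{equation}\label{low}
\int_\Sigma e^\varphi\mu_b\geq c\,e^{\varphi(x)-C_4H}\prod_j\tau_j(x).
\end{equation}
The function $\beta=4C_4\max_i\big(1-\frac12e^{\ell_i-\ell_i(x)+R}\big)$ is $C\theta$-psh and at most $4C_4$. It is at least $2C_4$ outside $\cW_R(x)$, and less than $-C_4$ on $\cW_{R-1}(x)$. So $\max(u,-C_4,\beta)$, extended by $\beta$ outside $\cW_R(x)$, is a uniformly bounded $C\theta$-psh function on $X$. It equals $u$ on the plurifine open set $\cW_{R-1}(x)\cap\{u>-C_4\}$, which contains $\Sigma$. Also $\theta+dd^cu\geq H^{-1}(\theta+dd^c\varphi)$. Lemma \ref{mass} gives
\begin{equation}\label{up}
\int_\Sigma(\theta+dd^c\varphi)^n\leq CH^n\prod_j\sigma_j(x)^{-1}.
\end{equation}
The left sides of (\ref{low}) and (\ref{up}) agree by (\ref{KE}). Hence $(\varphi-\Phi)(x)\leq C_5H$.

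Suppose $(\varphi-\Phi)(x)>C_5(2nR+3)$. Then $H>2nR+3$. So there is $x'\in\cW_R(x)$, outside $N_1$ and $f^{-1}D$, with $\varphi(x')>\varphi(x)+2nR+1$. As $\Phi(x')\leq\Phi(x)+2nR$, we get $(\varphi-\Phi)(x')>(\varphi-\Phi)(x)$. Repeating the step produces points at which $\varphi\to+\infty$. This is impossible, so $\varphi-\Phi\leq C_5(2nR+3)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{G}]
Since $Ric(\omega)=-\omega$, balls of bounded radius satisfy uniform doubling, Poincar\'e and mean value inequalities \cite{SC}. They also carry cutoff functions with bounded Laplacian \cite{CC}. Write $\Delta_\omega=\mathrm{tr}_\omega dd^c$ and $h=\varphi-\Phi$. By Theorem \ref{B}, $|h|\leq C$. By (\ref{ell}),
$$|\partial\ell_i|^2\leq n-\Delta_\omega h,\qquad\Delta_\omega(\pm\tfrac12\ell_i-h)\geq-n.$$
Integrating the first inequality against a cutoff bounds the mean of $|\partial\ell_i|^2$ on $\ball(x,4)$. By the Poincar\'e inequality, $\ell_i$ is boundedly close there, in mean square, to its average $\bar\ell_i$. The mean value inequality for $\pm\frac12(\ell_i-\bar\ell_i)-h$ then gives $|\ell_i-\bar\ell_i|\leq C$ on $\ball(x,2)$. So $\ball(x,1)$ lies in a box $Q=Q(\ell(x),C)$. This is the first assertion of part 2. By Lemma \ref{meas},
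\begin{equation}\label{volQ}
\Vol\,\ball(x,1)\leq\Vol\,Q\leq C\bar\sigma^{-1}.
\end{equation}

For the opposite inequality we use an auxiliary Monge-Amp\`ere equation, an idea taken from \cite{FGS,GPSS}. Apply Proposition \ref{sub} to $\Sigma=\ball(x,1)$, for which $\alpha\asymp\bar\sigma\,\Vol\,\Sigma$. We get $(\theta+dd^cg)^n\geq c\alpha^{-1/2}\omega^n$ on $\Sigma$. The mixed Monge-Amp\`ere inequality \cite{K2} gives $(\theta+dd^cg)\wedge\omega^{n-1}\geq c\alpha^{-1/(2n)}\omega^n$ there. Now $\theta+dd^cg=\omega+dd^c(g-\varphi)$, and $g-\varphi$ has bounded oscillation on $\ball(x,2)$. Integrating against a cutoff gives
$$c\alpha^{-1/(2n)}\Vol\,\Sigma\leq C\,\Vol\,\ball(x,2)\leq C\,\Vol\,\Sigma.$$
So $\alpha\geq c$, which proves part 1.

By part 1 and (\ref{volQ}), a box contains boundedly many points at mutual distance at least $2$. So its connected subsets have bounded diameter. By semialgebraic triviality \cite{BCR}, there is a single semialgebraic family of paths joining any two points of a fiber within that fiber. Along these paths each $\ell_i$ is piecewise monotone, with boundedly many pieces. Also $0\leq\ell_i\leq\log\sigma_1+C$. Hence each path splits into at most $C\max_{X_b}\log\sigma_1$ arcs, each contained in a box with $R=1$. This bounds the diameter above.

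The map $f$ is open, and $N_1$ is nowhere dense in each fiber. By compactness and the \L ojasiewicz inequality, for each $x\in X_b$ and $0<r<1$ there is $x'\in X_b$ with
\begin{equation}\label{away}
\dist(x,x')\leq r,\qquad\dist(x',N_1)\geq cr^C.
\end{equation}
In particular each fiber has a point where $\sigma_1\leq C$. Since $\log\sigma_1$ has bounded oscillation on unit balls, the lower bound for the diameter follows. This proves part 2.

For $s\in H^0(X_b,kK_{X_b})$ write $|s|_{FS}^2=|s|^2/\mu_b^k$, so that $|s|_\omega^2=e^{-k\varphi}|s|_{FS}^2$. The fiber is covered by $C(\log\Theta)^{2n}$ boxes with $R=1$. On each, $\int e^{-(k-1)\varphi}\mu_b\leq C\Theta$ by Theorem \ref{B} and Lemma \ref{meas}. At any point one of the sections $s_i^{k/q}$ has $|s|_{FS}\geq c$, while $|s|_{FS}\leq1$ everywhere. Since $\varphi\leq C$, this gives the lower bound in part 3.

Now let $s$ have $L^2$ norm one. The mean value inequality and part 1 give $|s|_\omega^2\leq C\prod\sigma_j$, that is,
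$$|s|_{FS}^2\leq C\prod_j\sigma_j^{1-k}\tau_j^{-k}.$$
So $|s|_{FS}\leq C$ on $X_b$, and $|s|_{FS}^2\leq C/\Theta$ at a point $x$ where the maximum $\Theta$ is attained. For $k$ large and divisible, the spaces of sections on all fibers form a vector bundle over $B$, generated by the forms of degree $k/q$. Since the fibers are reduced and $B$ is compact, $s$ is the restriction of such a form with bounded coefficients. Thus $|s|_{FS}^2$ is uniformly Lipschitz for the ambient distance. Take $x'$ as in (\ref{away}) with $r=1/\Theta$. Then $|s|_{FS}^2(x')\leq C/\Theta$ for every such $s$, and $e^{-k\varphi(x')}\leq C(\log\Theta)^{2nk}$. This bounds $\rho_k(x')$ as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{U}]
Canonically polarized $n$-folds of bounded volume form a bounded family \cite{Ko2}. By the remark after the definition in Section 2 and Noetherian induction, each is a fiber over $B\setminus D$ in one of finitely many stable families with semistable resolutions. On each family, Theorem \ref{G} shows that $\log\Theta$, $\max\log\prod\sigma_j$ and $1+\diam X_b$ are all comparable to $\max\log\sigma_1$. Parts 1 and 3 give the result.
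\end{proof}

\section{Examples}

\noindent{\bf Example 1.} Suppose that a point $p$ is isolated in the non-klt locus, and that at most $m$ lc divisors over $p$ meet, with $m$ attained. Then $p\in N_j$ for all $j$, and $p\in M_j$ exactly for $j\leq m$. Theorem \ref{A} reads
$$\varphi=-(n+m)\log\log\frac1{\dist(\cdot,p)}+O(1).$$
For the cone over a Calabi-Yau manifold $m=1$, as in the Calabi ansatz. For $d>n+2$, the projective closure of $\{z_0\cdots z_n+\sum z_i^d=0\}\subset\mathbf C^{n+1}$ is canonically polarized and singular only at the origin. There $m=n$, so the coefficient is $2n$.

\medskip
\noindent{\bf Example 2.} Let $X$ be the Baily-Borel compactification of a neat quotient of the Siegel space of genus $g\geq2$. Let $Z_i$ be the closure of the union of the boundary components of genus $g-i$. It has codimension $i(2g-i+1)/2$, and the deepest lc strata dominating its components have codimension $i(i+1)/2$. These add up to $i(g+1)$, so
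$$\varphi=-(g+1)\sum_{i=1}^g\log\psi_{Z_i}+O(1).$$
This agrees with the invariant volume density $(\det\mathrm{Im}\,Z)^{-(g+1)}$ on a Siegel set.

\medskip
\noindent{\bf Example 3.} Let $B$ be a curve, with coordinate $t$ at a point of $D$. For $p\in X_0$ let $c(p)$ and $m(p)$ be the numbers of indices $j$ with $p\in N_j$ and $p\in M_j$. Near $p$ the corresponding $\sigma_j$ and $\tau_j$ are at most $C|\log|t||$, and the others are bounded. This order is attained along a curve through $p$ that is not contained in $X_0$. If $X_0$ is not klt, Theorem \ref{G} gives, as $t\to0$,
$$\diam X_t\asymp\log|\log|t||,\qquad\min_x\Vol\,\ball(x,1)\asymp|\log|t||^{-\max c},$$
$$\min\rho_k=|\log|t||^{-\max((k-1)c+km)+o(1)}.$$
So the partial $C^0$ estimate holds along the family exactly when $X_0$ is klt. For a nodal curve $c=m=1$ at the nodes, and we recover the length and width of a hyperbolic collar. If $X_0$ has normal crossings, with at most $\kappa$ components meeting and $\kappa$ attained, the last exponent is $-(2k-1)(\kappa-1)$. This is the exponent in the upper bound that J. Sun \cite{Su} proved for that case.

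\end{document}
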